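\documentclass{amsart}
\usepackage{amssymb}

\newcommand\C{\mathbb C}
\newcommand\R{\mathbb R}
\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\newcommand\T{\mathbb T}
\newcommand\zp{{\Z^p}}
\newcommand\zo{{\Z[\mu]}}
\newcommand\Om{\Omega}
\newcommand\V{{V_\Omega}}
\newcommand\si{\sigma}
\newcommand\la{\lambda}
\newcommand\ep{\epsilon}
\newcommand\Cp{{C(\Omega)\rtimes\Z^p}}
\newcommand\Kp{K_0(C(\Omega)\rtimes\Z^p)}
\newcommand\tk{\tau^\mu_*}
\newcommand\cohom{\operatorname{H}}
\newcommand\cech{\check{\mathrm H}}
\newcommand\ch{\operatorname{ch}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title[Gap-labelling for Cantor systems]{Gap-labelling for Cantor systems\\
(Disproving a conjecture by J. Bellissard)}
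\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the gap-labelling theorem for actions of $\Z^p$ on the Cantor
set is false for every $p\geq 4$, even for free, minimal and uniquely ergodic
actions. It holds up to the factor $\lfloor p/2\rfloor!$, and this factor is
optimal in every dimension. The counterexamples are built from Rieffel's
projection and the Gysin sequence of a circle bundle, without index theory.
\end{abstract}
\maketitle

\section{Introduction}

Let $H$ be a Schr\"odinger operator describing an electron in an aperiodic
solid of dimension $p$. When the solid has finitely many local patterns of
each size, its translates are encoded by an action of $\zp$ on a Cantor set
$\Om$, and the frequencies of the patterns by an invariant probability measure
$\mu$. In the tight-binding representation, $H$ is a self-adjoint element of
the $C^*$-algebra $\Cp$. This algebra carries the trace
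$$
 \tau^\mu\Big(\sum_n f_nu_n\Big)=\int_\Om f_0\,d\mu\,,
$$
where the $u_n$ are the unitaries implementing the action. For an energy $E$ in
a gap of the spectrum, the spectral projection $\chi_{]-\infty,E]}(H)$ lies in
$\Cp$, and Shubin's formula identifies its trace with the integrated density of
states at $E$ (see \cite{Bellissard}). The gaps are therefore labelled by
elements of the countable group $\tk(\Kp)$.

Write $\zo=\mu(C(\Om,\Z))$ for the group generated by the measures of the
compact-open subsets of $\Om$. J. Bellissard predicted that it contains all the
labels.

\begin{conj}\label{conjecture}
{\bf (The Bellissard gap-labelling conjecture)}
Let $\zp$ act on a Cantor set $\Om$, with no invariant compact-open subset
other than $\emptyset$ and $\Om$, and let $\mu$ be a finite invariant measure.
Then
$$
 \tk(\Kp)=\zo\,.
$$
\end{conj}

This statement is the main theorem of M.-T. Benameur and H. Oyono-Oyono in
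\cite{BO}. Other proofs were proposed by J. Bellissard, R. Benedetti and
J.-M. Gambaudo \cite{BBG} and by J. Kaminker and I. Putnam \cite{KP}. All three
need the top component of a Chern character to be integral, and it has since
been recognized that this point was not established
\cite{GHK,BM,ADRS,Matui}. J. Liu, J. Rosenberg and R. Trevi\~no \cite{LRT}
found a four-dimensional tiling for which integrality fails, and suggested that
the conjecture might fail too. In their example, however, the defect is a
torsion class, which the trace does not see (see \cite{Matui}).

The purpose of this paper is to show that the main theorem of \cite{BO} admits
no proof, simple or otherwise: {\em it is false for every $p\geq4$}. We also
determine what should replace it. Throughout, we put
$$
 k=\lfloor p/2\rfloor\,,\qquad N=k!\,.
$$
For every action and every finite invariant measure, we have
(Theorem \ref{upper})
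$$
 \zo\ \subset\ \tk(\Kp)\ \subset\ \tfrac1N\,\zo\,,
$$
which is the conjecture when $p\leq3$. For every $p\geq4$, we construct a free,
minimal and uniquely ergodic action for which $N$ cannot be replaced by any
smaller positive integer (Theorem \ref{main}). For $p=4$, the crossed product
of this action contains a projection of trace $1/4$, although $1/4\notin\zo$.

The method is as follows. We start from a space $X$ of lattice gauge fields
with flux $1/N$ in each of $k$ coordinate planes. The crossed product of any
subsystem of $X$ contains a noncommutative torus, and hence a projection of
trace $N^{-k}$ (Section \ref{shift}). On the other hand, we find an integer
combination of unit tiles of $X$ which has no boundary and has total mass
$N^{k-1}$ (Section \ref{cycle}). It follows that no continuous integer valued
function has mean $N^{-k}$ for {\em all} invariant measures on $X$. A diagonal
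argument then produces {\em one} measure for which no such function has mean
$N^{-k}$ (Section \ref{disproof}).

Several ingredients are borrowed. The projection is that of M. Rieffel
\cite{Rieffel}. The complex of tiles in Section \ref{cycle} is in the spirit of
J. Anderson and I. Putnam \cite{AP}, and the nested blocks of Section
\ref{disproof} form a Toeplitz construction \cite{JK}. The divisibility of the
powers of a degree two class on a torus, on which Proposition \ref{gysin}
rests, was exploited in a very similar way for Severi--Brauer varieties by
J. Hotchkiss \cite[Theorem 6.1]{Hotchkiss} and by A. J. de Jong and A. Perry
\cite[Lemma 5.24]{dJP}.

\section{The mapping torus}\label{torus}

This section proves the part of the conjecture which is true. The construction
of the counterexamples does not depend on it.

For $p=1$ and $p=2$, the conjecture follows from elementary computations in
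$K$-theory, and for $p=3$ it is due to J. Bellissard, J. Kellendonk and
A. Legrand \cite{BKL}. For free actions with $p=4$ or $p=5$, H. Matui
\cite{Matui} proved it up to a factor $2$. In general, E. Akkermans, Y. Don,
J. Rosenberg and C. Schochet \cite{ADRS} pointed out that index theory gives it
up to some integer factor. We only have to make this factor explicit.

Let $\V=(\Om\times\R^p)/\zp$ be the mapping torus of the action, and let
$\ch^p:K^p(\V)\to\cech^p(\V,\Q)$ be the component of degree $p$ of the Chern
character. The group $\cech^p(\V,\Z)$ is isomorphic to the group of
coinvariants $C(\Om,\Z)_\zp$ \cite[\S4]{ADRS}. Integration against $\mu$ thus
defines the Ruelle--Sullivan map $C_\mu:\cech^p(\V,\Q)\to\R$, which sends the
integral classes onto $\zo$. We quote the following consequence of Connes' Thom
isomorphism \cite{Connes} and of the measured index theorem \cite{MS}. It
contains no assertion of integrality.

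\begin{theorem}[{\cite[\S9]{ADRS}, see also \cite[\S2]{KP}}]\label{index}
If $\zp$ acts freely on the Cantor set $\Om$ and $\mu$ is a finite invariant
measure, then
$$
 \tk(\Kp)=C_\mu\big(\ch^p(K^p(\V))\big)\,.
$$
\end{theorem}

\begin{theorem}\label{upper}
For every action of $\zp$ on a Cantor set $\Om$ and every finite invariant
measure $\mu$,
$$
 \zo\ \subset\ \tk(\Kp)\ \subset\ \tfrac1N\,\zo\,.
$$
In particular, Conjecture \ref{conjecture} holds for $p\leq3$.
\end{theorem}

\begin{proof}
The first inclusion comes from the projections of $C(\Om)$.

For the second one, suppose first that the action is free. It suffices to see
that $k!\,\ch^p$ takes its values in the image of $\cech^p(\V,\Z)$. If $p=2k$,
then $k!\,\ch^p$ is the $k$-th Newton polynomial in the Chern classes, which
has integer coefficients. If $p=2k+1$, we compute on the suspension of $\V$,
where products of classes of positive degree vanish. The next Newton polynomial
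then reduces to $(k+1)!\,\ch^{2k+2}=\pm(k+1)c_{k+1}$, so that
$k!\,\ch^{2k+2}=\pm c_{k+1}$.

For an arbitrary action and a prime $\ell$, let $\zp$ act on $(\Z_\ell)^p$ by
translations, where $\Z_\ell$ is the group of $\ell$-adic integers. The
diagonal action on $\Om\times(\Z_\ell)^p$ is free. For the product of $\mu$ and
the Haar measure, the measures of compact-open sets generate
$\bigcup_{a\geq0}\ell^{-a}\zo$, and $\Cp$ embeds in the new crossed product
with the same trace. So if $t\in\tk(\Kp)$, then $\ell^aNt\in\zo$ for some $a$.
Taking $\ell=2$ and $\ell=3$ gives $Nt\in\zo$.
\end{proof}

\section{The twisted shift}\label{shift}

From now on $p\geq4$, so that $N\geq2$. We put $A=\Z/N\Z$ and
$\zeta=\exp(2i\pi/N)$, and we denote by $\ep_1,\dots,\ep_p$ the standard basis
of $\zp$. An {\em invariant measure} will always be a probability measure.

\subsection{The space of configurations}

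Consider the bilinear form
$$
 \beta(m,n)=\sum_{j=1}^k m_{2j-1}\,n_{2j}\ \in A\,,\qquad m,n\in\zp\,.
$$
For a configuration $x:\zp\to A$ and $n\in\zp$, we set
$$
 (T_nx)(s)=x(s+n)+\beta(n,s)\,.
$$
These maps commute with the addition of constants, and
\begin{equation}\label{heisenberg}
 T_mT_nx=T_{m+n}x+\beta(n,m)\,.
\end{equation}
Hence the maps $x\mapsto T_nx+a$, with $n\in\zp$ and $a\in A$, form a group $G$
which is a central extension
\begin{equation}\label{extension}
 0\to A\to G\to\zp\to0\,.
\end{equation}

\begin{definition}
The {\em twisted shift} is the space $X=A^{\zp}/A$ of configurations modulo
constants, with the action of $\zp$ induced by the maps $T_n$.
\end{definition}

The space $X$ is a compact metrizable totally disconnected abelian group. The
action is affine, so it preserves the Haar probability measure $dx$.

We regard functions on $X$ as functions of a configuration. Such a function $F$
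is said to {\em depend on} $S\subset\zp$ if $F(x)$ is determined by $x|_S$. In
that case $F\circ T_n$ depends on $S+n$. Every element of the countable group
$C(X,\Z)$ depends on a finite set.

\subsection{The projection}

\begin{proposition}\label{projection}
Let $\mu$ be an invariant measure on a closed invariant subset $\Om$ of $X$.
Then $\Cp$ contains a projection $e$ with $\tau^\mu(e)=N^{-k}$.
\end{proposition}

\begin{proof}
We use the convention $u_nfu_n^*=f\circ T_n$. The function
$\phi_n(x)=\zeta^{x(n)-x(0)}$ is well defined on $X$, and
$\phi_m\cdot(\phi_n\circ T_m)=\zeta^{\beta(m,n)}\phi_{m+n}$. So the unitaries
$U_n=\phi_nu_n$ satisfy
$$
 U_mU_n=\zeta^{\beta(m,n)}U_{m+n}\,,\qquad
 \tau^\mu(U_n)=0\quad\text{for } n\neq0\,.
$$
For $1\leq j\leq k$, let $v_j=U_{\ep_{2j-1}}$ and $w_j=U_{\ep_{2j}}$. Then
$v_jw_jv_j^*=\zeta w_j$, and the unitaries with different indices $j$ commute.

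Identify the unit circle with $\R/\Z$. For $|t|\leq1/2$, let
$f(t)=\max(0,1-N|t|)$. Let $g$ be equal to $\sqrt{f-f^2}$ on $[-1/N,0]$ and to
$0$ elsewhere. These continuous functions satisfy
\begin{gather*}
 g(t)\,g(t+\tfrac1N)=0\,,\qquad g(t)\big(f(t)+f(t+\tfrac1N)\big)=g(t)\,,\\
 f(t)^2+g(t)^2+g(t-\tfrac1N)^2=f(t)\,.
\end{gather*}
Since conjugation by $v_j$ translates functions of $w_j$ by $1/N$, these
identities show that
$$
 e_j=g(w_j)v_j+f(w_j)+v_j^*g(w_j)
$$
is a projection. The $e_j$ commute, so $e=e_1\cdots e_k$ is a projection.

A monomial $\prod_jw_j^{n_j}v_j^{m_j}$ has trace zero unless all its exponents
vanish. Hence, for continuous functions $h_j$, the trace of
$\prod_jh_j(w_j)v_j^{m_j}$ is $\prod_j\int h_j$ if all the $m_j$ vanish, and is
zero otherwise. We obtain $\tau^\mu(e)=(\int f)^k=N^{-k}$.
\end{proof}

\subsection{Substitutions}

For a positive integer $\la$, let $Q_\la=\{0,\dots,\la-1\}^p$.

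\begin{definition}
Let $\la\equiv1\pmod N$ and let $P:Q_\la\to A$ be any map. The
{\em substitution} of scale $\la$ and pattern $P$ is the continuous map
$\si:X\to X$ given by
$$
 (\si x)(\la s+q)=x(s)+P(q)-\beta(s,q)\,,\qquad s\in\zp,\ q\in Q_\la\,.
$$
\end{definition}

The map $\si$ is injective, since $(\si x)(\la s)=x(s)+P(0)$. The restriction
of $\si x$ to $Q_\la$ is $P$ up to a constant. Moreover
\begin{equation}\label{intertwine}
 T_{\la n}\,\si=\si\,T_n\,,
\end{equation}
because, as $\la=1$ in $A$, both sides send $x$ to the configuration whose
value at $\la s+q$ is $x(s+n)+\beta(n,s)+P(q)-\beta(s,q)$. If $\si'$ has scale
$\la'$ and pattern $P'$, then $\si\si'$ is the substitution of scale $\la\la'$
and pattern $\la q'+q\mapsto P'(q')+P(q)-\beta(q',q)$.

To $\si$ and $F\in C(X,\Z)$, we associate
$$
 X_\si=\bigcup_{q\in Q_\la}T_q\,\si(X)\,,\qquad
 F^\si=\sum_{q\in Q_\la}F\circ T_q\circ\si\ \in C(X,\Z)\,.
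$$
By (\ref{intertwine}), the nonempty compact set $X_\si$ is invariant, and
$$
 X_{\si\si'}\subset X_\si\,,\qquad (F^\si)^{\si'}=F^{\si\si'}\,.
$$

\begin{proposition}\label{averages}
Let $\si$ be a substitution of scale $\la$ and pattern $P$, and let
$F\in C(X,\Z)$ depend on $\{-L,\dots,L\}^p$.
\begin{enumerate}
\item For each invariant measure $\nu$ on $X$, there is an invariant measure
$\nu'$ on $X$ such that $\nu(F^\si)=\la^p\nu'(F)$.
\item For each invariant measure $\mu$ on $X_\si$, we have
$\min F^\si\leq\la^p\mu(F)\leq\max F^\si$.
\item If $y|_{Q_\la}=P$, then for all $x\in X$,
$$
 \Big|F^\si(x)-\sum_{q\in Q_\la}F(T_qy)\Big|\leq4pL\,\|F\|_\infty\,\la^{p-1}\,.
$$
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Take $\nu'=\la^{-p}\sum_{q\in Q_\la}(T_q\si)_*\nu$, which is invariant by
(\ref{intertwine}).

(2) For $y=T_q\si x$ with $q\in Q_\la$, formula (\ref{intertwine}) gives
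$$
 \sum_{n\in Q_{R\la}}F(T_ny)=\sum_{s\in Q_R}F^\si(T_sx)+O(R^{p-1})\,,
$$
uniformly in $y$. The sum on the right lies between $R^p\min F^\si$ and
$R^p\max F^\si$. Integrate with respect to $\mu$, divide by $R^p$ and let
$R\to\infty$.

(3) We have $F(T_q\si x)=F(T_qy)$ whenever $q+\{-L,\dots,L\}^p\subset Q_\la$,
and at most $2pL\la^{p-1}$ points $q$ of $Q_\la$ fail this condition.
\end{proof}

\section{The fundamental cycle}\label{cycle}

Let $I=\{0,1\}^p$ be the set of vertices of the unit cube, and let
$I_j=\{s\in I;\ s_j=0\}$. A {\em tile} is an element of the finite group
$B=A^I/A$. The functions on $X$ which depend on $I$ are the functions on $B$,
so we may pair them with an element $z=\sum z_b[b]$ of the free abelian group
$\Z[B]$ by $\langle z,F\rangle=\sum z_bF(b)$.

\begin{definition}
An element $z$ of $\Z[B]$ is a {\em cycle} if
$\langle z,h\circ T_{\ep_j}-h\rangle=0$ for every $j$ and every function $h$ on
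$X$ depending on $I_j$. Its {\em mass} is $\langle z,1\rangle$.
\end{definition}

The coefficients of a cycle are allowed to be negative. We shall obtain a cycle
of mass $N^{k-1}$ from the homology of the group $G$, for which we use the
standard facts of \cite[Chapters I--IV]{Brown}.

\begin{proposition}\label{gysin}
The image of $\cohom_p(G,\Z)\to\cohom_p(\zp,\Z)\cong\Z$ contains $N^{k-1}$.
\end{proposition}

\begin{proof}
Let $Y=\T^p\times\C P^k$. Its integral cohomology is torsion free. It is
generated by the standard classes $t_1,\dots,t_p$ of degree one on $\T^p$ and
by the generator $c$ of $\cohom^2(\C P^k,\Z)$. The class
$\theta=\sum_{j=1}^kt_{2j-1}t_{2j}$ satisfies
$$
 \theta^k=k!\;t_1\cdots t_{2k}=N\,t_1\cdots t_{2k}\,,\qquad \theta^{k+1}=0\,.
$$
Therefore
$$
 \gamma=\frac1N\sum_{j=0}^k(Nc)^{k-j}\theta^j
 =N^{k-1}c^k+N^{k-2}c^{k-1}\theta+\dots+c\,\theta^{k-1}+t_1\cdots t_{2k}
$$
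is an {\em integral} class of degree $2k$, and
$$
 (Nc-\theta)\,\gamma=\tfrac1N\big((Nc)^{k+1}-\theta^{k+1}\big)=0\,.
$$
Let $M\to Y$ be the principal circle bundle with Euler class $Nc-\theta$. By
exactness of the Gysin sequence
$$
 \cohom_p(M,\Z)\longrightarrow\cohom_p(Y,\Z)
 \xrightarrow{\ (Nc-\theta)\,\cap\ }\cohom_{p-2}(Y,\Z)\,,
$$
the class $\gamma\cap[Y]$ is the image of some $\alpha\in\cohom_p(M,\Z)$. If
$\pi:M\to\T^p$ denotes the projection, then
$$
 \langle t_1\cdots t_p,\pi_*\alpha\rangle
 =\langle t_1\cdots t_p\,\gamma,[Y]\rangle=N^{k-1}\,.
$$

It remains to factor $\pi$, up to homotopy, through the classifying space $BG$.
By (\ref{heisenberg}), the extension (\ref{extension}) has cocycle
$(m,n)\mapsto\sum_jm_{2j}n_{2j-1}$. This is a sum of cup products of coordinate
homomorphisms, and its class in $\cohom^2(\zp,A)=\cohom^2(\T^p,A)$ is
$\pm\theta$ modulo $N$. On $M$ the Euler class vanishes, so $\pi^*\theta$ is
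divisible by $N$. Since $\cohom^2(\pi_1M,A)\to\cohom^2(M,A)$ is injective, the
pull-back of the extension to $\pi_1M$ splits. In other words,
$\pi_1M\to\zp$ lifts to $G$, which gives the required factorization.
\end{proof}

\begin{proposition}\label{mass}
There is a cycle of mass $N^{k-1}$.
\end{proposition}

\begin{proof}
Give $\R^p$ its standard decomposition into cubical cells, with the product
orientations, and write $\kappa^0$ for the set of vertices of a closed cell
$\kappa$. A {\em labelled cell} is a pair $(\kappa,x)$ with
$x\in A^{\kappa^0}$. Let $D_*$ be the chain complex freely generated by the
labelled cells, with the usual boundary, each face receiving the restricted
label. The element $T_n+a$ of $G$ sends $(\kappa,x)$ to the cell $\kappa-n$
labelled by $s\mapsto x(s+n)+\beta(n,s)+a$. This action is free on labelled
cells, so $D_*$ is a complex of free $\Z[G]$-modules.

We claim that
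\begin{equation}\label{exact}
 D_p\to D_{p-1}\to\dots\to D_0\to\Z\to0
\end{equation}
is exact. The group generated by the labellings of $\kappa$ is
$\bigotimes_{s\in\kappa^0}\Z[A]$, and restriction to a face applies the
augmentation $\Z[A]\to\Z$ to the factors which are dropped. Split $\Z[A]$ as
the sum of the line spanned by the zero label and of the augmentation ideal
$J$. The tensor product becomes $\bigoplus_{S\subset\kappa^0}J^{\otimes S}$.
Restriction to a face is the identity on $J^{\otimes S}$ if the face contains
$S$, and is zero otherwise. Thus, as a complex of abelian groups,
$$
 D_*=\bigoplus_SJ^{\otimes S}\otimes D^S_*\,.
$$
Here $S$ runs over the subsets of $\zp$ which lie in some cell, and $D^S_*$ is
the cellular chain complex of $\R^p$ modulo the cells which do not contain $S$.

For $S=\emptyset$, we find the chain complex of the contractible space $\R^p$.
For $S\neq\emptyset$, the complex $D_*^S$ is a tensor product of $p$ complexes,
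one for each coordinate. If the coordinate takes two values on $S$, the factor
is $\Z$ in degree one. If it takes one value, the factor is a surjection
$\Z^2\to\Z$ from degree one to degree zero. In both cases it is homotopy
equivalent to $\Z$ in degree one. So $D^S_*$ has homology in degree $p$ only,
and the claim follows because $J$ is a free abelian group.

We can therefore complete (\ref{exact}) to a free resolution of $\Z$ over
$\Z[G]$ by adding modules in degrees greater than $p$. Forgetting the labels
maps this resolution to the cellular chain complex of $\R^p$, which is a free
resolution over $\Z[\zp]$. (We use the zero map above degree $p$; this gives a
chain map because $\R^p$ has no nonzero cellular $p$-cycle.) On coinvariants,
this map computes $\cohom_p(G,\Z)\to\cohom_p(\zp,\Z)$.

Now $(D_p)_G=\Z[B]$ and $(D_{p-1})_G=\bigoplus_j\Z[A^{I_j}/A]$, and the $j$-th
component of the boundary of a tile $b$ is
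$$
 \pm\big([(T_{\ep_j}b)|_{I_j}]-[b|_{I_j}]\big)\,.
$$
Hence the kernel of the boundary is exactly the group of cycles defined above,
and each class of $\cohom_p(G,\Z)$ is represented by such a cycle. Its image in
$\cohom_p(\zp,\Z)\cong\Z$ is its mass, up to the choice of a generator.
Proposition \ref{gysin} completes the proof.
\end{proof}

\section{Disproof of the Bellissard conjecture}\label{disproof}

The cycle of Proposition \ref{mass} restricts the values which an integer
valued function can take on all the invariant measures at once.

\begin{proposition}\label{rigidity}
Let $F\in C(X,\Z)$ and $r\in\R$. If $\nu(F)=r$ for every invariant measure
$\nu$ on $X$, then $r\in N^{1-k}\Z$.
\end{proposition}

\begin{proof}
Suppose first that $F$ depends on $I$. The characters of $X$ are the functions
$x\mapsto\zeta^{\sum_s\xi(s)x(s)}$, where $\xi:\zp\to A$ has finite support and
$\sum_s\xi(s)=0$. Say that a function has {\em type} $S$ if it is a linear
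combination of characters for which the support of $\xi$ is exactly $S$.
Functions of different types are orthogonal in $L^2(X,dx)$, and composition
with $T_n$ turns type $S$ into type $S+n$.

The Fourier expansion of $F$ reads $F=\sum_{S\subset I}F_S$ with $F_S$ of type
$S$. Each $F_S$ is real, since $\xi$ and $-\xi$ have the same support, and
$F_\emptyset=r$ since $dx$ is invariant. If $S$ is nonempty and does not meet
$I_j$, then $h=F_S\circ T_{-\ep_j}$ has type $S-\ep_j\subset I_j$, and
$F_S=h+(h\circ T_{\ep_j}-h)$. Doing this for each coordinate in turn, we obtain
\begin{equation}\label{decomposition}
 F=r+\Phi+\sum_{j=1}^p(h_j\circ T_{\ep_j}-h_j)\,,
\end{equation}
where $h_j$ depends on $I_j$, and where $\Phi$ is a sum of real functions whose
types are subsets of $I$ meeting every $I_j$. On such a subset each coordinate
has minimum $0$, so no nonzero translate of it is again such a subset. Hence
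\begin{equation}\label{orthogonal}
 \int\Phi\,dx=0\,,\qquad \int\Phi\cdot(\Phi\circ T_n)\,dx=0
 \quad\text{for }n\neq0\,.
\end{equation}

We show that $\Phi=0$ by testing it against a Riesz product. Choose $\delta>0$
with $\delta\|\Phi\|_\infty\leq1$. For $n\in3\zp$, the functions
$1+\delta\,\Phi\circ T_n$ are nonnegative, have integral $1$, and depend on the
pairwise disjoint sets $I+n$. So the formula
$$
 d\rho=\prod_{n\in3\zp}(1+\delta\,\Phi\circ T_n)\;dx
$$
defines a product probability measure on $A^{\zp}$, and hence a probability
measure $\rho$ on $X$, which is invariant under $3\zp$. Its average
$$
 \nu=3^{-p}\sum_{q\in\{-1,0,1\}^p}(T_q)_*\rho
$$
is invariant under $\zp$. For $q\in\{-1,0,1\}^p$, the set $I+q$ meets none of
the sets $I+n$ with $n\in3\zp$ and $n\neq0$. Using (\ref{orthogonal}), we get
$$
 \nu(\Phi)=3^{-p}\sum_q\int(\Phi\circ T_q)(1+\delta\Phi)\,dx
 =3^{-p}\,\delta\int\Phi^2\,dx\,.
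$$
But $\nu(\Phi)=\nu(F)-r=0$ by (\ref{decomposition}). Thus $\Phi=0$. Pairing
(\ref{decomposition}) with a cycle $z$ of mass $N^{k-1}$ now gives
$$
 N^{k-1}r=\langle z,F\rangle\in\Z\,.
$$

In the general case, after composing $F$ with some $T_n$, we may assume that it
depends on a cube $Q_\la$ with $\la\equiv1\pmod N$. Let $\si$ be any
substitution of scale $\la$. For $q\in Q_\la$, the function $F\circ T_q$
depends on $Q_{2\la}$, and $(\si x)|_{Q_{2\la}}$ is determined by $x|_I$. So
$F^\si$ depends on $I$. By Proposition \ref{averages}(1), it has integral
$\la^pr$ for every invariant measure, and the first case gives
$\la^pN^{k-1}r\in\Z$. The same holds with $\la+N$ in place of $\la$. Since
$\la$ and $\la+N$ are coprime, $N^{k-1}r\in\Z$.
\end{proof}

We can now construct the counterexamples.

\begin{theorem}\label{main}
Let $p\geq4$, $k=\lfloor p/2\rfloor$ and $N=k!$. There is a free minimal action
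of $\zp$ on a Cantor set $\Om$, with a unique invariant probability measure
$\mu$, and there is a projection $e\in\Cp$, such that $\tau^\mu(e)=N^{-k}$ and
$$
 d\cdot\tau^\mu(e)\notin\zo\qquad
 \text{for every integer $d$ not divisible by $N$.}
$$
In particular, Conjecture \ref{conjecture} is false for every $p\geq4$, and the
factor $N$ in Theorem \ref{upper} is optimal.
\end{theorem}

\begin{proof}
Consider the following countable list of conditions on a substitution $\si$.
\begin{itemize}
\item[(a)] For $F\in C(X,\Z)$ and $r=dN^{-k}$ with $N\nmid d$: no invariant
measure $\mu$ on $X_\si$ satisfies $\mu(F)=r$.
\item[(b)] For $F\in C(X,\Z)$ and an integer $m\geq1$: any two invariant
measures $\mu,\mu'$ on $X_\si$ satisfy $|\mu(F)-\mu'(F)|\leq1/m$.
\item[(c)] For $n\in\zp\setminus\{0\}$: the map $T_n$ has no fixed point in
$X_\si$.
\end{itemize}
We claim that, given a substitution $\si$ of scale $\Lambda$ and one condition
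of the list, there is a substitution $\si'$ such that $\si\si'$ satisfies this
condition. The scale of $\si'$ will be denoted by $\la$.

For (a), note that $\Lambda^pr\notin N^{1-k}\Z$, because
$\Lambda\equiv1\pmod N$. By Proposition \ref{rigidity}, some invariant measure
$\nu$ on $X$ satisfies $\nu(F^\si)\neq\Lambda^pr$. Changing the signs of $F$
and $r$ if necessary, we may assume that $\nu(F^\si)>\Lambda^pr$. For each
$\la$, a function being somewhere at least equal to its mean, there is a
configuration $y$ with
$$
 \sum_{q\in Q_\la}F^\si(T_qy)\geq\la^p\,\nu(F^\si)\,.
$$
Let $\si'$ have pattern $y|_{Q_\la}$. Proposition \ref{averages}(3), applied to
$F^\si$ and $\si'$, gives
$$
 \min F^{\si\si'}\geq\la^p\,\nu(F^\si)-O(\la^{p-1})\,,
$$
and the right-hand side exceeds $(\Lambda\la)^pr$ when $\la$ is large. By
Proposition \ref{averages}(2), we then have $\mu(F)>r$ for every invariant
measure $\mu$ on $X_{\si\si'}$.

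For (b), the same estimate shows that
$\max F^{\si\si'}-\min F^{\si\si'}=O(\la^{p-1})$, whatever the pattern of
$\si'$. By Proposition \ref{averages}(2), any sufficiently large scale works.

For (c), choose $\la$ so that $Q_\la$ contains four distinct points $s$, $s'$,
$s+n$, $s'+n$, and choose the pattern $P$ of $\si'$ so that
$$
 P(s+n)+\beta(n,s)-P(s)\neq P(s'+n)+\beta(n,s')-P(s')\,.
$$
Then $T_n$ fixes no point of $\si'(X)$. If it fixed a point of $X_{\si\si'}$,
it would fix the whole orbit of that point, and hence some point $\si\si'x$.
We would get $\si T_n\si'x=T_{\Lambda n}\si\si'x=\si\si'x$, contradicting the
injectivity of $\si$. This proves the claim.

Enumerate the conditions, and use the claim to choose substitutions
$\si_1,\si_2,\dots$ such that $\si_1\cdots\si_j$ satisfies the $j$-th one. The
nonempty compact invariant sets $X_{\si_1\cdots\si_j}$ decrease. Let $\Om$ be a
minimal nonempty closed invariant subset of their intersection.

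By (c), the action on $\Om$ is free. Being infinite and minimal, $\Om$ has no
isolated point, so it is a Cantor set. It has no non-trivial invariant
compact-open subset, again by minimality. It carries an invariant measure $\mu$
because $\zp$ is amenable, and $\mu$ is unique by (b). Every compact-open
subset of $\Om$ is the intersection of $\Om$ with a compact-open subset of $X$,
so that
$$
 \zo=\{\mu(F);\ F\in C(X,\Z)\}\,.
$$
By (a), this group contains no number $dN^{-k}$ with $N\nmid d$. The projection
$e$ is provided by Proposition \ref{projection}.
\end{proof}

\begin{remark}
In view of Theorem \ref{index}, the top component of the Chern character of
this mapping torus is not integral, even modulo torsion. So the step which
fails in \cite{BO} is the integrality statement, Proposition 8 of the arXiv
version. It was deduced there from results of \cite{FH} on torsion and on the
image of the Chern character; the torsion-freeness asserted in \cite{FH} was
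already known to fail \cite{GHK}.
\end{remark}

\begin{remark}
The map sending $x$ to the family of tiles $((T_nx)|_I)_{n\in\zp}$ identifies
$\Om$ with a subshift over the finite alphabet $B$. The number $N^{-k}$ labels
an open gap of an operator of finite range over this subshift. Indeed, let $H$
be a self-adjoint finite linear combination of the $U_n$ with
$\|H-(1-e)\|<1/4$. Then $1/2$ is not in the spectrum of $H$, and
$\chi_{]-\infty,1/2]}(H)$ is within $1/2$ of $e$, so it has trace $N^{-k}$. We
make no claim beyond Theorem \ref{upper} for the special class of
cut-and-project quasi-crystals, which motivated the conjecture.
\end{remark}

\end{document}
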